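\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent\textsc{#1}\ }

\title{Short lifetimes suffice in the frog model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Place a Poisson($\lambda$) number of sleeping frogs on each vertex of a
connected graph, and one active frog at a root. An active frog takes $t$ steps
of a random walk and wakes every frog on its way. We show that on any graph with
$n$ vertices and bounded degree, a lifetime $t=O(\lambda^{-2}\log^2 n)$ suffices
for all vertices to be visited, with high probability. This proves a conjecture
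of Benjamini, Fontes, Hermon and Machado, with the best possible exponent. On
vertex-transitive graphs of bounded degree, we show that full coverage occurs
when the expected range of one frog is of order $\lambda^{-1}\log n$. We also
prove that on every infinite transitive graph of superlinear growth, and for
every $\lambda>0$, the process survives with positive probability once $t$ is
large enough.
\end{abstract}

\section{Introduction and results}

The \emph{frog model} with finite lifetime describes an epidemic carried by
moving agents. Let $G$ be a connected simple graph with vertex set $V$, maximum
degree $\Delta$ and root $o$. Fix a density $\lambda\in(0,1]$ and an integer
lifetime $t$. Independently, every vertex receives a Poisson($\lambda$) number
of sleeping frogs, and one extra active frog is planted at $o$. Each active frog
takes $t$ steps of a simple random walk and then dies. The frogs at a vertex
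become active when that vertex is first visited. Let $R$ be the set of vertices
that are ever visited.

When $G$ has $n$ vertices, its \emph{susceptibility} $S$ is the smallest $t$ for
which $R=V$. (The same walks are used for all $t$.) Put
\[
L=\frac{\log n}{\lambda}.
\]
We write \emph{whp} for ``with probability $1-o(1)$ as $n\to\infty$''. The
graph, the root and $\lambda$ may all depend on $n$.

Benjamini, Fontes, Hermon and Machado \cite{BFHM} showed, for a wide range of
$\lambda$, that $S$ has order $L^2$ on the cycle and order $L$ on regular
expanders. They also found its asymptotics on tori of dimension at least two.
Hermon \cite{Her} showed that, for fixed $\lambda$, it has order
$\log n\log\log n$ on complete trees of fixed arity. It is conjectured in
\cite{BFHM} that for fixed $\lambda$ and $\Delta$ the susceptibility of
\emph{every} graph is polylogarithmic in $n$, and the cycle is suggested as the
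worst case. We know of no earlier polylogarithmic bound in this generality.
Benjamini and Hermon \cite{BH} proved a bound $O(\log^3n)$ in a related model,
where walkers are linked when they meet. That relation is symmetric, while
waking is not.

On an infinite graph, one asks whether $R$ can be infinite. Alves, Machado and
Popov \cite{AMP} studied this for geometric lifetimes. For the present model,
Angel, de la Riva, Hermon and Shi \cite{ARHS} proved that a large $t$ gives
survival at any density in two classes of graphs: nonamenable graphs of bounded
degree, and quasi-transitive graphs of superlinear polynomial growth. The same
is conjectured for all transitive graphs of superlinear growth; see
\cite{BFHM,ARHS}.

\head{main results.}
We prove both conjectures. Let $\kappa\ge1$ be the edge-connectivity of $G$.

\begin{theorem}\label{thm:all}
There is an absolute constant $C$ such that, for every connected graph on $n$
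vertices and $8(\log n)/n\le\lambda\le1$, whp
\[
S\le C\,\frac{\Delta}{\kappa}\left(\frac{\log n}{\lambda}\right)^2 .
\]
\end{theorem}

Thus, up to a constant factor, the cycle is the worst graph of bounded degree.
Vertex-transitive graphs have $\kappa=\Delta$ \cite{Mad}, so the cycle is also
the worst transitive graph of any degree.

For transitive graphs we can say more. Let $\varrho(t)$ be the expected number
of distinct vertices on a $t$-step random walk, and let
$\tau(x)=\min\{t:\varrho(t)\ge x\}$. Let $\ell$ be the smallest radius of a ball
with at least $L$ vertices.

\begin{theorem}\label{thm:trans}
Fix $\Delta$ and $\epsilon\in(0,1)$. There is a constant $C=C(\Delta,\epsilon)$
such that, if $G$ is vertex-transitive of degree $\Delta$ and
$\lambda=n^{-o(1)}$, then whp
\[
\tau((1-\epsilon)L)\le S\le\max\{\tau((1+\epsilon)L),\,C\ell^2\}
\qquad\text{and}\qquad
(1-\epsilon)L\le\varrho(S)\le CL .
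\]
\end{theorem}

In particular, $\lambda\varrho(S)/\log n\to1$ in probability whenever
$\ell^2=o(\tau(L))$. Since $\tau(L)\ge L-1$, this holds whenever
$\ell=o(\sqrt L)$, that is, when balls grow faster than quadratically.

In an infinite graph, a \emph{minimal cutset} of a vertex $z$ is an
inclusion-minimal set of edges whose removal leaves $z$ in a finite component.
We use the following condition, for some constant $C_0\ge1$:
\begin{equation}\label{eq:cutsets}
\text{for all $k$, every vertex has at most $C_0^k$ minimal cutsets of size $k$.}
\end{equation}

\begin{theorem}\label{thm:inf}
Let $G$ be an infinite connected graph of bounded degree that satisfies
\eqref{eq:cutsets}. Then, for every $\lambda\in(0,1]$,
\[
\lim_{t\to\infty}\PP(R\text{ is infinite})=1 .
\]
Without the planted frog, when only the frogs at $o$ start active, the survival
probability is positive for all large $t$. In particular, both statements hold
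on every quasi-transitive graph of superlinear growth.
\end{theorem}

The last sentence follows from two known theorems. Bond percolation has $p_c<1$
on quasi-transitive graphs of superlinear growth \cite{DGRSY}. Easo, Severo and
Tassion \cite{EST} proved that \eqref{eq:cutsets} holds whenever, for some
$p<1$, the probability of lying in an infinite open cluster is bounded below
uniformly over the vertices.

\head{remarks and open questions.}
The factor $\Delta/\kappa$ cannot be removed from Theorem~\ref{thm:all}. If two
cliques of size $\Delta$ are joined by one edge, the expected number of
crossings of that edge is $O(t/\Delta)$. We do not know whether the constant in
Theorem~\ref{thm:trans} must depend on $\Delta$. When $\ell^2=o(\tau(L))$, one
may also ask whether, whp, $S$ is exactly the first $t$ at which every vertex
other than $o$ lies on the path of a frog born elsewhere. Finally, we have not
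tried to find the best dependence of $t$ on $\lambda$ in Theorem~\ref{thm:inf}.

\section{Proof sketch}\label{sec:sketch}

Let $P$ be the transition matrix of the walk that moves to each neighbor with
probability $1/\Delta$ and otherwise stays put. It is symmetric, and on a
regular graph it is the simple random walk. Erasing the idle steps gives a
simple random walk, so using $P$ can only shrink $R$. From now on, frogs move
according to $P$, and $t\ge1$.

Under $\PP_v$, let $\gamma$ be the set of vertices of a $t$-step walk from $v$,
independent of the frogs. Put
\[
K=\frac1{t+1}\sum_{i=0}^tP^i,\qquad g=\sup_wK(w,w).
\]
Inner products use counting measure. For a function $f$ and an edge $xy$, write
$|\nabla f|=|f(x)-f(y)|$, and let $\sum_F$ denote a sum over the edges of a
subgraph $F$. Thus $\sum_G|\nabla f|^2=\Delta\ip{f}{(I-P)f}$.

A finite $2k$-edge-connected graph has $k$ edge-disjoint spanning trees
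\cite{NW,Tut}. When $G$ is finite, we may therefore fix a family $\mathcal F$ of
edge-disjoint spanning trees with $\kappa/3\le|\mathcal F|\le n$. For every $f$,
some $F\in\mathcal F$ satisfies
\begin{equation}\label{eq:tree}
\sum_F|\nabla f|^2\le\frac{3\Delta}{\kappa}\ip{f}{(I-P)f}.
\end{equation}
The first lemma collects what we need about one walk.

\begin{lemma}\label{lem:walk}
For all vertices $v,w$, all $W\subset V$ and all $k>0$:
\begin{enumerate}
\item[(a)] $\PP_v(w\in\gamma)\ge K(v,w)/g$;
\item[(b)] $\EE_v\min\{1,g|\gamma\cap W|\}\ge K(v,W)/2$;
\item[(c)] $\PP_v(|\gamma|<k)\le2gk$;
\item[(d)] $g\le\max\{2/n,\,5\sqrt{\Delta/(\kappa t)}\}$ if $G$ is finite, and
$g\le5\sqrt{\Delta/t}$ if $G$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_w$ be the fraction of the times $0,\dots,t$ that the walk spends at
$w$. Then $\EE_v\xi_w=K(v,w)$. The Markov property gives (a), and also
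$\EE_v\xi_w^2\le2gK(v,w)$. For (b), take expectations in
\[
\min\{1,g|\gamma\cap W|\}\ge\sum_{w\in W}\min\{\xi_w,g\}
\ge\sum_{w\in W}\Big(\xi_w-\frac{\xi_w^2}{4g}\Big).
\]
For (c), use $\sum_w\xi_w^2\ge1/|\gamma|$ and Markov's inequality.

For (d), let $f=K(w,\cdot)$ and $m=f(w)$. Since
$(I-P)K=(I-P^{t+1})/(t+1)$, we have $\ip{f}{(I-P)f}\le m/t$. Fewer than $2/m$
vertices have $f>m/2$. So if $m>2/n$, the tree in \eqref{eq:tree} contains a
path of at most $2/m$ edges from $w$ to a vertex with $f\le m/2$. By
Cauchy--Schwarz, $m^3/8\le3\Delta m/(\kappa t)$, which is the claim. When $G$ is
infinite, take the path in $G$ itself.
\end{proof}

\head{sketch of the proof.}
The strategy comes from the proof by Broutin, Devroye and Lugosi \cite{BDL} that
sparse Bluetooth networks are connected. They explore from one vertex. While the
explored set is sparse, fresh random choices mostly find new vertices, so the
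set grows until it is dense in some cell. Density then passes to the neighboring
cells.

In \cite{BDL} the cells form a grid and are treated in a fixed order. In a
general graph, the process may have to alternate between sparse growth and dense
propagation many times, in places that cannot be predicted. We handle all these
phases at once, by guessing where the \emph{final} set $R$ is dense and paying
for the guess.

\begin{itemize}
\item \textsc{a sparse set keeps growing.} (Section~\ref{sec:growth}).
For a given set $T$, the process is unlikely to stop while many visited vertices
could still send frogs to many new vertices outside $T$.

\item \textsc{propagating the density.} (Section~\ref{sec:dense}).
A vertex around which $R$ is dense belongs to $R$. It follows that $R$ is well
approximated by a slowly varying function.

\item \textsc{guessing the dense cells.} (Section~\ref{sec:guess}).
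A level set of this function is specified by a few edges of a tree. There are
few enough such sets for a union bound.

\item \textsc{conclusion.} (Sections~\ref{sec:final} and~\ref{sec:inf}).
Two choices of cells give Theorems~\ref{thm:all} and~\ref{thm:trans}. On an
infinite graph, the guess is made at random during the exploration.
\end{itemize}

Several other tools are borrowed. Counting cuts through a packing of trees is
due to Karger \cite{Kar}. Comparing a set with its smoothing by the heat kernel
is familiar from Ledoux's proof of Buser's inequality \cite{Led}. The averaging
over automorphisms is that of Coulhon and Saloff-Coste \cite{CSC}. The random
guess is an instance of the method of mixtures \cite{Rob}, and random walks are
also used to generate cutsets in \cite{EST}.

\section{Growth process: a sparse set keeps growing}\label{sec:growth}

Let $R_0$ be the range of the planted frog. We keep a list of the visited
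vertices. At step $i$, take the first listed vertex $v_i$ that is still
unexplored, reveal the paths of its frogs, and append the new vertices in their
order along these paths. Call the resulting set $R_i$. Every initial segment of
the list is connected. If $R$ is finite, the process stops after $|R|$ steps.

Fix $\theta>0$. For $T\subset V$, define
\[
\Gamma(T)=\sum_{v\in R}\EE_v\min\{1,\theta|\gamma\setminus(R\cup T)|\},
\]
where the expectation is over $\gamma$ only. We allow $T$ to grow during the
exploration. Let $T_0\subset T_1\subset\cdots$, where $T_i$ is determined by the
first $i$ steps and by randomness independent of the frogs. Let $T$ be the last
of these sets, and put
\[
X_i=\min\{1,\theta|R_i\setminus(R_{i-1}\cup T_{i-1})|\}.
\]

\begin{lemma}\label{lem:growth}
We have
\[
\EE\Big[\exp\Big(\frac\lambda3\Gamma(T)-\sum_iX_i\Big)
\one_{\{|R|<\infty\}}\,\Big|\,R_0\Big]\le1 .
\]
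In particular, if $G$ is finite and $T$ is fixed, then for every $x$,
\begin{equation}\label{eq:growth}
\PP\Big(\frac\lambda3\Gamma(T)-\theta|R\setminus T|\ge x\Big)\le e^{-x}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a_i=\EE_{v_i}\min\{1,\theta|\gamma\setminus(R_{i-1}\cup T_{i-1})|\}$. Given
the past, $v_i$ has a frog with probability $1-e^{-\lambda}$. So the conditional
mean of $X_i$ is at least $(1-e^{-\lambda})a_i$. We have $1-e^{-x}\ge(1-1/e)x$
on $[0,1]$, and $(1-1/e)^2>1/3$. Hence the conditional mean of $e^{-X_i}$ is at
most $e^{-\lambda a_i/3}$, and $\exp\sum_{j\le i}(\lambda a_j/3-X_j)$ is a
supermartingale. If $R$ is finite, then $\sum_ia_i\ge\Gamma(T)$, and Fatou's
lemma gives the first claim. For fixed $T$ we have
$\sum_iX_i\le\theta|R\setminus T|$, so \eqref{eq:growth} follows from Markov's
inequality.
\end{proof}

\section{Propagating the density}\label{sec:dense}

Until Section~\ref{sec:inf}, the graph is finite. Put
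\[
U=V\setminus R,\qquad \Phi=\ip{\one_R}{K\one_U}=\ip{\one_U}{(I-K)\one_U}.
\]
Note that $\Phi>0$ unless $R=V$.

\begin{lemma}\label{lem:hazard}
Let $\eta>0$. With probability at least $1-n^{-\eta}$, every $w\in U$ satisfies
\[
\sum_{v\in R}\PP_v(w\in\gamma)\le(1+\eta)L .
\]
\end{lemma}

\begin{proof}
The frogs at $v$ all miss $w$ with probability
$\exp(-\lambda\PP_v(w\in\gamma))$. Therefore
\[
\one_{\{w\notin R_i\}}\exp\Big(\lambda\sum_{j\le i}\PP_{v_j}(w\in\gamma)\Big)
\]
is a martingale of mean at most one. Apply Markov's inequality to its final
value, and sum over $w$.
\end{proof}

We will use Lemma~\ref{lem:hazard} to show that $U$ has positive density around
each of its points. The density is measured by the kernel
\[
K'=\tfrac12K(I+P^{t+1})=\frac1{2t+2}\sum_{i=0}^{2t+1}P^i .
\]
The next lemma is deterministic.

\begin{lemma}\label{lem:smooth}
Let $\alpha\in(0,1)$ and $t\ge\Delta/\kappa$. Suppose that $K'\one_U\ge\alpha$
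on $U$. Then there is a function $\psi:V\to[0,1]$, equal to one on $U$, such
that
\[
\sum_{v\in R}\psi(v)\le\frac{5\Phi}\alpha,\qquad
\min_{F\in\mathcal F}\sum_F|\nabla\psi|\le C_\alpha\Phi\sqrt{\frac\Delta{\kappa t}},
\qquad
\sum_G|\nabla\psi|\le\frac{C_\alpha\Delta\Phi}{\sqrt t},
\]
where $C_\alpha$ depends on $\alpha$ only.
\end{lemma}

\begin{proof}
Let $x\in[-1,1]$ be an eigenvalue of $P$. The corresponding eigenvalues $k$ and
$k'$ of $K$ and $K'$ satisfy $0\le k'\le k\le1$. Averaging the inequality
$1-x^{t+1}\le(1-x^i)+(1-x^{t+1-i})$ over $i=1,\dots,t$ gives
$1-x^{t+1}\le4(1-k)$. Hence
\[
1-k'\le3(1-k),\qquad
(1-x)k'^2\le(1-x)k=\frac{1-x^{t+1}}{t+1}\le\frac{4(1-k)}t .
\]
So the function $f=K'\one_U$ satisfies
\begin{equation}\label{eq:f}
\sum_{v\in R}f(v)\le3\Phi,\qquad \ip{f}{(I-P)f}\le\frac{4\Phi}t .
\end{equation}
Let $\psi=\min\{1,(3f/\alpha-1)_+\}$. Then $\psi=1$ on $U$ and
$\psi\le3f/(2\alpha)$, which gives the first bound.

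The set $Z=\{\alpha/6<f<\alpha\}$ lies in $R$, so $|Z|\le18\Phi/\alpha$. An edge
on which $\psi$ changes either has both ends in $Z$, or has
$|\nabla f|\ge\alpha/6$. Consequently, if a subgraph $F$ has $m$ edges inside
$Z$, then
\[
\sum_F|\nabla\psi|\le\frac3\alpha\Big(m\sum_F|\nabla f|^2\Big)^{1/2}
+\frac{18}{\alpha^2}\sum_F|\nabla f|^2 .
\]
For the tree in \eqref{eq:tree} we have $m\le|Z|$, and for $F=G$ we have
$m\le\Delta|Z|$. The other two bounds now follow from \eqref{eq:f}.
\end{proof}

\section{Guessing the dense cells}\label{sec:guess}

A \emph{grid} is a pair $(F,c)$, where $F$ is a tree in $G$, not necessarily
spanning, and $c$ maps $V$ to the vertices of $F$. Its \emph{cells} are the
fibers of $c$.

\begin{lemma}\label{lem:guess}
Fix $A>0$ and suppose that $g\le2/L$. Let at most $n$ grids be chosen
independently of the frogs. Then the following event has probability $o(1)$:
$R\ne V$, and there are a chosen grid $(F,c)$ and a function $\psi:V\to[0,1]$,
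equal to one on $U$, with
\begin{equation}\label{eq:fit}
\sum_{v\in R}\psi(v)\le A\Phi,\qquad
\sum_{v\in V}|\psi(v)-\psi(c(v))|+L\sum_F|\nabla\psi|\le\frac\Phi{400}.
\end{equation}
\end{lemma}

\begin{proof}
Condition on the grids. Take $\theta=g$, and write
$\Lambda(T)=\lambda\Gamma(T)/3-g|R\setminus T|$. Say that $T$ has
\emph{cost} $b$ if $T=c^{-1}(Y)$ for a chosen grid $(F,c)$ and a set $Y$ of
vertices of $F$ with $b$ boundary edges in $F$. These edges determine $Y$ up to
complement, so at most $2n^{b+1}$ sets have cost $b$. By \eqref{eq:growth} and
Lemma~\ref{lem:walk}(c), the following statements hold whp:
\begin{enumerate}
\item[(i)] $\Lambda(T)\le4b\log n$ for every $b\ge1$ and every $T$ of cost $b$;
\item[(ii)] $\Lambda(\emptyset)\le(\log n)^{1/4}$ and
$\lambda|R_0|\ge(\log n)^{1/2}$.
\end{enumerate}
We show that, for large $n$, they exclude the event in the lemma.

Suppose that $R\ne V$ and \eqref{eq:fit} holds. Choose $y$ uniformly in $(0,1)$.
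Let $Y$ be the set of vertices of $F$ with $\psi<y$, let $b$ be its number of
boundary edges in $F$, and let $T=c^{-1}(Y)$. The means of $|R\setminus T|$,
$|T\cap U|$ and $Lb$ are at most $(A+1)\Phi$, $\Phi/400$ and $\Phi/400$. So for
some $y$,
\[
|R\setminus T|\le4(A+1)\Phi,\qquad |T\cap U|\le\frac\Phi{100},\qquad
b\le\frac\Phi{100L}.
\]
Since $K$ is doubly stochastic, Lemma~\ref{lem:walk}(b) gives
\[
\Gamma(T)\ge\tfrac12\ip{\one_R}{K\one_{U\setminus T}}
\ge\tfrac12(\Phi-|T\cap U|)\ge\Phi/4 .
\]
As $g\le2\lambda/\log n$, we get $\Lambda(T)\ge\lambda\Phi/20$ for large $n$.

If $b\ge1$, this contradicts (i), because $4b\log n\le\lambda\Phi/25$. If $b=0$,
then $T$ is $\emptyset$ or $V$. Since $\Gamma(V)=0$, we must have $T=\emptyset$.
But then $\Lambda(\emptyset)\ge\lambda|R|/(80(A+1))$, which contradicts (ii).
\end{proof}

\section{Final step: proofs of Theorems~\ref{thm:all} and~\ref{thm:trans}}
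\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $t=\lceil C(\Delta/\kappa)L^2\rceil$ with $C\ge400$. Since $L\le n/8$,
Lemma~\ref{lem:walk}(d) gives $g\le1/(4L)$. By Lemma~\ref{lem:walk}(a) and
Lemma~\ref{lem:hazard} with $\eta=1$, whp $K\one_R\le2Lg\le1/2$ on $U$. Then
$K'\one_U\ge\frac12K\one_U\ge1/4$ on $U$, so Lemma~\ref{lem:smooth} applies with
$\alpha=1/4$.

Use the grids $(F,\mathrm{id})$ with $F\in\mathcal F$. If $C$ is a large enough
absolute constant, one of them satisfies \eqref{eq:fit} with $A=20$. By
Lemma~\ref{lem:guess}, $R=V$ whp.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
By transitivity, $K(w,w)=g$ and $\sum_v\PP_v(w\in\gamma)=\varrho(t)$ for all
$w$. Counting visits to $w$ up to time $2t$ gives
\begin{equation}\label{eq:hit}
\PP_v(w\in\gamma)\le2K'(v,w)/g .
\end{equation}
Together with Lemma~\ref{lem:walk}(a), this shows that
$1/g\le\varrho(t)\le2/g$.

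\smallskip
\noindent(i) \emph{The upper bound on $S$.}
Let $t=\max\{\tau((1+\epsilon)L),C\ell^2\}$, where $C$ is a large integer. Then
$g\le2/L$. By Lemma~\ref{lem:hazard} with $\eta=\epsilon/2$, whp every $w\in U$
satisfies
\[
\sum_{v\in U}\PP_v(w\in\gamma)\ge\varrho(t)-(1+\epsilon/2)L
\ge\frac{\epsilon\varrho(t)}4\ge\frac\epsilon{4g}.
\]
By \eqref{eq:hit}, Lemma~\ref{lem:smooth} then applies with $\alpha=\epsilon/8$.
Let $\psi$ be the function it gives.

Take a maximal set of \emph{centers} at mutual distances greater than $2\ell$.
Their balls of radius $\ell$ are disjoint, so there are at most $n/L$ centers.
Let $c(v)$ be a center nearest to $v$; it is within distance $2\ell$ of $v$. The
centers of adjacent cells are within distance $5\ell$ of each other. So some
tree $F$ with at most $5\ell n/L$ edges contains all centers.

Let $\sigma$ be a uniformly random automorphism of $G$, independent of the
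frogs. For every edge $xy$, the mean of $|\psi(\sigma x)-\psi(\sigma y)|$ is at
most $(2/n)\sum_G|\nabla\psi|$. For the grid $(\sigma F,\sigma c\sigma^{-1})$,
the left side of the second inequality in \eqref{eq:fit} therefore has mean at
most
\[
(2\ell n+5\ell n)\,\frac2n\sum_G|\nabla\psi|
\le\frac{14C_\alpha\Delta\ell\,\Phi}{\sqrt t}\le\frac\Phi{800},
\]
provided $C$ is large. Choose $n$ such grids independently. With probability at
least $1-2^{-n}$, one of them satisfies \eqref{eq:fit} with $A=40/\epsilon$. By
Lemma~\ref{lem:guess}, $S\le t$ whp.

\smallskip
\noindent(ii) \emph{The lower bound on $S$.}
The obstruction, as in \cite{BFHM}, is a vertex that no frog can reach. Let
$t=\tau((1-\epsilon)L)-1$. Since $1/g\le\varrho(t)<L$, Lemma~\ref{lem:walk}(d)
gives $t\le25\Delta L^2=n^{o(1)}$. Let all the Poisson frogs walk, and let $N$
be the number of vertices that they miss. Each vertex is missed with probability
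$p=e^{-\lambda\varrho(t)}\ge n^{\epsilon-1}$.

Let $x_{vw}$ be the expected number of these frogs that visit both $v$ and $w$.
Then $x_{vw}\le\lambda\varrho(t)$ and $\sum_wx_{vw}\le(t+1)\lambda\varrho(t)$.
By convexity,
\[
\operatorname{Var}N=\sum_{v,w}p^2(e^{x_{vw}}-1)
\le\sum_{v,w}\frac{p\,x_{vw}}{\lambda\varrho(t)}\le(t+1)np .
\]
Thus $N\ge np/2>t+1$ whp. The planted frog cannot visit all the missed vertices,
so $S>t$.

\smallskip
\noindent(iii) \emph{The bounds on $\varrho(S)$.}
The function $\varrho$ is nondecreasing and subadditive, and its increments are
at most one. So it remains to show that $\varrho(t)=O(L)$ for $t=2\ell^2$. Let
$M=(1+1/t)I-P$ and $\varphi(v)=(1-\operatorname{dist}(o,v)/\ell)_+$. The support
of $\varphi$ has fewer than $L$ vertices, so
$\ip{\varphi}{M\varphi}\le2L/\ell^2$. Since $t$ is even,
$(1+1/t-x)^{-1}=O(\sum_{i\le t}x^i)$ uniformly on $[-1,1]$. Hence
$M^{-1}(o,o)=O(tg)$. By Cauchy--Schwarz,
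\[
1=\varphi(o)^2\le M^{-1}(o,o)\ip{\varphi}{M\varphi}=O(gL),
\]
and so $\varrho(t)\le2/g=O(L)$.
\end{proof}

\section{Infinite graphs: proof of Theorem~\ref{thm:inf}}\label{sec:inf}

Lemma~\ref{lem:growth} is still available, but a union bound over all vertices
is not. We therefore guess each dense piece of $R$ when the exploration first
meets it. A piece may have too many holes for us to locate them all, so we only
locate the holes that a walk from its boundary is likely to find.

Write $\partial B$ for the edge boundary of a set $B$. Let $\mu$ be the measure
on two-sided trajectories $(\omega_i)_{i\in\mathbb Z}$ of $P$ under which
$\omega_0$ has counting measure. It is invariant under shifts and time reversal.
Write $\omega[i,j]=\{\omega_i,\dots,\omega_j\}$.

Let $A$ be a finite connected set and let $z\in A$. A \emph{filling} of $A$ is
the union of $A$ with some of the finite components of $V\setminus A$. A filling
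$B$ is a \emph{block} for $(A,z)$ if $B\setminus A$ contains no neighbor of $z$
and
\begin{equation}\label{eq:block}
\mu\big(\omega[0,t]\text{ meets both }V\setminus B\text{ and }B\setminus A\big)
\le|\partial B| .
\end{equation}

\begin{lemma}\label{lem:block}
Let $t\ge\Delta$ and $a=12C_0t(t+1)$. For each vertex $z$ there is a random
finite set $B_z$ such that, for every finite connected set $A\ni z$,
\[
\EE\big[a^{|\partial B_z|}\,\one_{\{B_z\text{ is a block for }(A,z)\}}\big]\ge1 .
\]
\end{lemma}

\begin{proof}
Call a finite connected set \emph{full} if its complement has no finite
component. A full set $Y\ni y$ is determined by $y$ and $\partial Y$, and
$\partial Y$ is a minimal cutset of $y$. By \eqref{eq:cutsets}, there is a
probability measure $\nu_y$ on these sets with
$\nu_y(Y)\ge(2C_0)^{-|\partial Y|}$.

Start with a set $B$ of law $\nu_z$. While $B$ is nonempty, do one of the
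following, each with probability $1/3$:
\begin{itemize}
\item stop;
\item let $y$ be a uniform neighbor of $z$;
\item let $y$ be the position, at a uniform time in $\{0,\dots,t\}$, of a walk
started at the inner end of a uniform edge of $\partial B$.
\end{itemize}
In the last two cases, remove from $B$ a set of law $\nu_y$ and repeat. Let
$B_z$ be the final set.

Suppose that the current set $B$ is a filling of $A$ but not a block. We claim
that the next round picks some $y\in B\setminus A$ with probability at least
$p=1/(6t(t+1))$. This is clear if $z$ has a neighbor in $B\setminus A$.
Otherwise \eqref{eq:block} fails. Up to time reversal, a path counted there
enters $B$ and later visits $B\setminus A$. Hence
\[
|\partial B|<2t\sum_{vw\in\partial B,\ v\in B}\ \sum_{i=0}^tP^i(v,B\setminus A),
\]
and the third option proves the claim. The component $Y$ of $V\setminus A$ that
contains $y$ is full. Removing it leaves a filling with
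$|\partial B|+|\partial Y|$ boundary edges.

Since $a=2C_0/p$, induction on the number of filled components shows the
following: given that the current set is a filling $B$, the expectation in the
lemma is at least $a^{|\partial B|}/3$. (If $B$ is a block, as $A$ itself is,
use the option to stop.) Finally, the largest filling of $A$ is full, and
$a\ge6C_0$.
\end{proof}

We now define the dense part of $R$. Let $J=\lceil96/\lambda\rceil$ and
$\theta=1/J$. Let $s$ be a large even integer and let $t=s^4$. By monotonicity,
it is enough to consider such $t$. Suppose that $R$ is finite. Starting from
$R$, repeatedly delete a vertex $v$ for which
\[
\mu\big(\omega[0,s]\text{ lies in the current set and contains }v\big)<1/2 .
\]
Let $\Theta$ be the set that remains when no deletion is possible.

The guess is made as follows. Begin with $T=\emptyset$, and treat the vertices
in the order in which they are listed. If the vertex $z$ is already in $T$, skip
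it. Otherwise \emph{pass} with probability $e^{-\theta}$, and with the remaining
probability add an independent copy of $B_z$ to $T$. Let $T_i$ be the set
obtained once $R_i$ has been treated. These sets are of the kind allowed in
Lemma~\ref{lem:growth}. Call the guess \emph{correct} if, at every vertex $z$
that is not skipped,
\begin{itemize}
\item it passes when $z\notin\Theta$;
\item it adds a block for $(A,z)$ when $z$ lies in a component $A$ of $\Theta$.
\end{itemize}

Consider a correct guess at the moment when it adds a block $B$ for $(A,z)$. An
earlier block cannot meet $A$, for it would then contain all of $A$, including
$z$. So the earlier blocks and the earlier listed vertices avoid $A$. If there
are any, they form a connected set that contains a neighbor of $z$. By the
definition of a block, they avoid $B$.

Thus the blocks are disjoint, and a passed vertex never enters $T$. The blocks
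are also nonadjacent, because their boundary edges start in distinct components
of $\Theta$. For the final set $T\supset\Theta$, put
\[
D=R\setminus T,\qquad W=V\setminus(R\cup T),\qquad H=T\setminus\Theta,\qquad
b=|\partial T| .
\]
Then $D$ is the set of passed vertices, and $b$ is the sum of $|\partial B|$
over the blocks. By \eqref{eq:block},
\begin{equation}\label{eq:holes}
\mu\big(\omega[0,t]\text{ meets both }V\setminus T\text{ and }H\big)\le b .
\end{equation}

\begin{lemma}\label{lem:gain}
If $s$ is large enough in terms of $\lambda$ and $\Delta$, every correct guess
satisfies
\[
\Gamma(T)\ge\frac{|D|}8+\Big(\frac{\sqrt s}{12\Delta}-1\Big)b .
\]
\end{lemma}

\begin{proof}
Let $E$ be the event that $\omega_0\in R$ and $\omega[0,s]$ meets $W$. We first
bound $\mu(E)$ from below. For $v\in\Theta$, let $q_i$ be the probability that a
walk from $v$ stays in $\Theta$ for $i$ steps, and let $h(v)=\sum_{i<s}q_i$.
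Since $v$ cannot be deleted and $q_i$ is nonincreasing,
\[
\frac12\le\sum_{i=0}^sq_iq_{s-i}\le2q_{s/2}\,h(v)\le\frac{4h(v)^2}s .
\]
So $h(v)\ge\sqrt s/3$. Let $vw\in\partial T$ with $v\in\Theta$. By time
reversal, the $s$-step paths that start in $\Theta$ and first leave it through
$vw$ have measure $h(v)/\Delta$. The paths that start in $D$ have measure $|D|$.

All these paths start in $R$ and meet $V\setminus T$. Those that meet $H$ have
measure at most $b$, by \eqref{eq:holes}. Those that avoid both $H$ and $W$ lie
in $\Theta\cup D$ and meet $D$. Charge each of them to the first of its vertices
to be deleted, which belongs to $D$. This shows that they have measure at most
$|D|/2$. Therefore
\begin{equation}\label{eq:E}
\mu(E)\ge\frac{|D|}2+\Big(\frac{\sqrt s}{3\Delta}-1\Big)b .
\end{equation}

Next we compare $\mu(E)$ with $\Gamma(T)$. Let $m=2J(t+1)g$, which is $O(s^2)$
by Lemma~\ref{lem:walk}(d). Let $E'\subset E$ be the event that, in addition,
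the path avoids $H$ during $[0,t]$ and is in $W$ at no more than $m$ of these
times. Condition on the path from time $0$ to its first visit to $W$. The
expected time that it spends during $[0,t]$ at its first $J$ distinct vertices
of $W$ is at most $m/2$. So this time is at most $m$ on at least half of $E$.
The paths from $R$ that visit $J$ or more vertices of $W$ by time $t$ have
measure at most $\Gamma(T)$. With \eqref{eq:holes}, we get
\begin{equation}\label{eq:E'}
\mu(E')\ge\mu(E)/2-\Gamma(T)-b .
\end{equation}

We bound $\mu(E')$ by double counting. Whenever $E'$ occurs with time $i$ as the
origin, let $i$ send one unit to each $j\in(i+s,i+t]$ with $\omega_j\in R$. It
sends at least $t-s-m\ge t/2$ units. Suppose that $j$ receives something, and
let $i_0$ be its earliest sender. Each sender $i$ to $j$ has a visit to $W$
during $[i,i+s]\subset[i_0,i_0+t]$. So $j$ has at most $m(s+1)$ senders.
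Moreover, $\omega_j\in R$ and $\omega[j-t,j]$ meets $W$. By time reversal, this
event has measure at most $J\Gamma(T)$. Shift invariance now gives
\[
\frac t2\,\mu(E')\le m(s+1)J\,\Gamma(T).
\]
Since $t=s^4$, we have $\mu(E')\le\Gamma(T)$ for large $s$. Then \eqref{eq:E'}
gives $\Gamma(T)\ge\mu(E)/4-b/2$, and \eqref{eq:E} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Fix a configuration of frogs in which $R$ is finite. Let $\EE_*$ denote
expectation over the guess, and let $\beta=\log(a/(1-e^{-\theta}))=O(\log s)$.
Give weight $e^\theta$ to a correct pass, weight $e^{\beta|\partial B|}$ to a
correctly added block $B$, and weight zero to any incorrect decision. By
Lemma~\ref{lem:block}, each decision has conditional mean weight at least one.
There are at most $|R|$ decisions, so
\begin{equation}\label{eq:mix}
\EE_*\big[e^{\theta|D|+\beta b}\,\one_{\{\text{correct}\}}\big]\ge1 .
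\end{equation}

In a correct guess, at most $b$ steps of the exploration add a block, and each
of them has $X_i\le1$. In any other step, all new vertices outside $T_{i-1}$
belong to $D$. Hence $\sum_iX_i\le\theta|D|+b$. By Lemma~\ref{lem:gain} and
$\theta\le\lambda/96$, for large $s$,
\[
\frac\lambda3\Gamma(T)-\sum_iX_i-(\theta|D|+\beta b)
\ge\frac\lambda{48}\big(|D|+s^{1/4}b\big)
\ge\frac\lambda{48}\min\{|R_0|,s^{1/4}\}.
\]
The last inequality holds because $b=0$ forces $D=R$. Combining this with
\eqref{eq:mix} and Lemma~\ref{lem:growth}, we obtain
\[
\PP(R\text{ is finite}\mid R_0)
\le\exp\Big(-\frac\lambda{48}\min\{|R_0|,s^{1/4}\}\Big).
\]
By parts (c) and (d) of Lemma~\ref{lem:walk}, $|R_0|\to\infty$ in probability as
$s\to\infty$. This proves the first statement. Without the planted frog, the
same argument applies with $R_0=\{o\}$, and the survival probability is at least
$1-e^{-\lambda/48}$.
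\end{proof}

\end{document}
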